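\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbf R}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\N{\mathcal N}
\def\m{\mathfrak m}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\RCD{\mathrm{RCD}}
\def\Hess{\operatorname{Hess}}

\begin{document}

\title[Brownian motion under a lower Ricci bound]{Brownian motion under a lower Ricci bound:\\ strong solutions, approximation and linearization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every $\RCD(K,N)$ space, and from every starting point, Brownian motion is an invertible non-anticipating function of a Euclidean Brownian motion. Thus its filtration is Brownian, and for a generic moving frame the development equation has a pathwise unique strong solution. Nothing is assumed about the boundary, the singular set or collapsing. As a consequence, Tsirelson's triple point theorem for harmonic measure holds on these spaces. The proof constructs a random walk, driven by a Euclidean Brownian motion, which shadows the given path. We also realise the damped parallel translation as the almost sure derivative of a Lipschitz family of Brownian motions.
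\end{abstract}

\maketitle

\section{Introduction}

{\bf A.} Let $(M,\rho,\m)$ be an $\RCD(K,N)$ space with $K\in\R$ and $N<\infty$. This is a metric measure space with quadratic energy which has, in the synthetic sense, Ricci curvature at least $K$ and dimension at most $N$. We assume that $\m$ has full support and that $M$ is not a point. Examples are compact manifolds with convex boundary, arbitrary convex bodies, Alexandrov spaces, and Ricci limit spaces, collapsed or not.

Let $P_t=e^{t\Delta/2}$ be the heat semigroup and $p_t$ its kernel. A Brownian motion on $M$, relative to a filtration $(\mathcal G_t)$, is a continuous adapted process with $\E[f(X_{t+s})|\mathcal G_t]=P_sf(X_t)$. On a manifold with boundary this is the reflected Brownian motion. We write $\P_x$ for its law from $x$. We fix $o\in M$ and denote by $(\F_t)$ the augmented natural filtration under $\P_o$.

The tangent module of $M$ has a constant dimension $n\ge1$, the essential dimension. We fix a Borel orthonormal basis of it, so that gradients and 1-forms become $\R^n$-valued functions. Let $\T$ be the space of test functions (Appendix~\ref{app-rcd}). A \emph{moving frame} is a predictable $O(n)$-valued functional $U_t$ of the path. It gives rise to the development equation
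\begin{equation}\label{sde}
df(X_t)=\<\nabla f(X_t),U_t(X)\,dB_t\>+\tfrac12\Delta f(X_t)\,dt\quad(f\in\T),\qquad X_0=o .
\end{equation}
A solution is a pair of Brownian motions, $X$ on $M$ and $B$ on $\R^n$, relative to one filtration, which satisfies \eqref{sde}.

For every frame a solution exists and is unique in law. Whether $X$ can be computed from $B$ is another matter. On $\R$ the frame $U_t=\operatorname{sign}X_t$ gives Tanaka's equation, which has no strong solution, while the frame $U_t=1$ has one. On three half lines glued at a point no frame has a strong solution, by a theorem of B.~Tsirelson \cite{Ts}. Yet that space is doubling and rectifiable and satisfies a Poincar\'e inequality.

On a smooth manifold with boundary, M.~Arnaudon and X.-M.~Li \cite{AL} use penalisation to select a reflected Brownian motion as a strong solution. They also show that the damped parallel translation $(W_t)$ is its derivative in a weak sense, and they ask for a derivative in the strong sense. We study what remains of this picture when only the Ricci bound is kept. (1) Can a frame be selected for which \eqref{sde} has a strong solution? (2) Is $(W_t)$ the almost sure derivative of a family of Brownian motions? Both answers are positive, and the first is our main result.

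\medskip
{\bf B.} The classical constructions rest on Lipschitz estimates for the coefficients and on a description of the boundary. Neither is available here: the singular set may be dense, and the basis above is only measurable. We therefore reverse the usual order. We first fix a random walk $Y$ as an explicit function of a Euclidean Brownian motion $B$. Then we choose $B$, as a function of $X$, so that $Y$ follows $X$.

Curvature enters in three ways. First, by the Laplacian comparison theorem, letting $X$ and $Y$ move independently for a time $\tau$ increases $\E\rho(X,Y)^2$ by only $O(\tau)$. So a set of small \emph{measure}, for instance a neighbourhood of the boundary, can be ignored however often it is visited. Secondly, two exact Brownian motions have a coupling under which $\E\rho^2$ grows at most exponentially. Thirdly, outside a set of small measure this coupling can be transferred to the pair $(X,Y)$ with an error $o(\tau)$ per step. This is the delicate point, because $\rho^2$ is not smooth and the pair may stay on the cut locus. We write $\rho^2$ as a sum over dyadic scales of heat flows of nonnegative functions, and use Bochner's inequality to sum the errors. Where these functions are too large, independent motion already brings the two points closer.

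\medskip
{\bf C. Historical Remarks.} The construction of Brownian motion on a manifold by development is due to J.~Eells, K.~D.~Elworthy and P.~Malliavin. For manifolds with boundary, and for the damped parallel translation, see \cite[N.~Ikeda and S.~Watanabe]{IW}. Strong solutions in convex Euclidean domains are due to H.~Tanaka \cite{Ta}. On $\RCD$ spaces Brownian motion was obtained from its Dirichlet form in \cite[L.~Ambrosio, N.~Gigli and G.~Savar\'e]{AGS}. Its stability in law is studied in \cite[K.~Suzuki]{Su}, and its couplings in \cite[K.-T.~Sturm]{St} and \cite{BHS}. These are constructions in law. We know of no earlier strong construction on general $\RCD$, Ricci limit or Alexandrov spaces.

The predictable representation property does not make a filtration Brownian \cite{DFST,Ts}. Positive results based on couplings were given in \cite[M.~\'Emery and W.~Schachermayer]{ES} and \cite[M.~\'Emery]{Em}, for filtrations whose only difficulty is at time zero. We use a density theorem from \cite{Em}. Our passage from approximate to exact generators is a category argument, of the kind introduced by Burton and Rothstein in Ornstein's isomorphism theory.

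Families of diffusions with derivative $(W_t)$ were constructed on manifolds without boundary in \cite[M.~Arnaudon, K.~A.~Coulibaly and A.~Thalmaier]{ACT}. The reflected flow in a smooth Euclidean domain was differentiated by K.~Burdzy \cite{Bu}. Transports associated with general dominated semigroups have recently been constructed by K.~Misumi \cite{Mi}, and we claim no novelty for the existence of $(W_t)$.

\section{Outline and Main Theorems}

In \S\ref{sec-walk} we define the walk $Y$. It depends on two parameters $h$ and $\eta$, has time step $\tau=(1+\eta)h$, and is a non-anticipating function of the Brownian motion which drives it.

\medskip
{\bf Theorem \ref{shadow}.} {\it There are $n$-dimensional $(\F_t)$-Brownian motions $B^{h,\eta}$ such that the walks driven by them converge to $X$, uniformly on bounded time intervals in probability, as $h\to0$ and then $\eta\to0$.}
\medskip

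From this we deduce the main theorem in \S\ref{sec-select}.

\medskip
{\bf Theorem \ref{main}.} {\it For every $\RCD(K,N)$ space and every starting point $o$, the filtration $(\F_t)$ is generated by an $n$-dimensional Brownian motion. The moving frames for which \eqref{sde} has a pathwise unique strong solution form a dense $G_\delta$ set.}
\medskip

Thus the path space of $M$ is isomorphic, together with its filtration, to the classical Wiener space over $\R^n$. The following consequence is due to Tsirelson \cite{Ts} when $M=\R^n$.

\medskip
{\bf Corollary \ref{triple}.} {\it Harmonic measures of three disjoint bounded open subsets of $M$ satisfy $\omega_1\wedge\omega_2\wedge\omega_3=0$.}
\medskip

In \S\ref{sec-lin} we turn to the linearization. Since $(W_t)$ is defined for almost every starting point, the initial curve is taken to be random.

\medskip
{\bf Theorem \ref{deriv}.} {\it Let $\gamma$ be a random uniformly Lipschitz curve whose marginals have uniformly bounded densities. There is a family of Brownian motions $X_t(u)$, relative to one filtration and Lipschitz in $u$, such that $X_0(u)=\gamma(u)$ and, almost surely, $\partial_uX_t(u)=W_t(X(u))\,\dot\gamma(u)$ for almost every $u$.}
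\medskip

The frames in Theorem \ref{main} depend on the past, as the parallel frame of the classical development does, but they are not canonical. We do not obtain a flow defined from all starting points at once, and we do not claim that the family in Theorem \ref{deriv} is a function of a single Euclidean Brownian motion.

The estimate behind Theorem \ref{shadow} is stated as Theorem \ref{step} and proved in \S\ref{sec-proof}. Appendix~\ref{app-rcd} lists the facts (A1)--(A5) on $\RCD$ spaces which we use. Appendix~\ref{app-coup} contains three lemmas on couplings.

\section{A random walk which shadows the Brownian motion}\label{sec-walk}

\subsection{The driving noise}
For $f\in\T$ let $\mathsf M^f_t=f(X_t)-f(X_0)-\frac12\int_0^t\Delta f(X_s)ds$. Under every $\P_x$ these are martingales with brackets $\int_0^t\<\nabla f,\nabla g\>(X_s)ds$. Null sets of $\m$ play no role, since $X_s$ has a density for $s>0$.

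For $F\in\T^n$ let $\nabla F$ be the matrix with rows $\nabla F_1,\dots,\nabla F_n$. By (A3) and (A4) there are a countable partition of $M$ into bounded Borel sets $A_i$, maps $F^i\in\T^n$ and numbers $\lambda_i>0$ such that
$$G^i:=\nabla F^i(\nabla F^i)^T\ge2\lambda_iI\quad\hbox{a.e. on }A_i .$$
Set
$$\beta=\sum_i\int_0^\cdot 1_{A_i}(X_s)(\nabla F^i)^{-1}(X_s)\,d\mathsf M^{F^i}_s .$$
Computing brackets shows that $\beta$ is an $n$-dimensional Brownian motion and that $\mathsf M^f=\int\<\nabla f(X),d\beta\>$ for all $f\in\T$. Hence \eqref{sde} is equivalent to
\begin{equation}\label{BU}
B=\int_0^\cdot U_s(X)^T\,d\beta_s .
\end{equation}
This gives weak existence and uniqueness in law.

We shall need a version of $\beta$ adjusted to the starting point. Define the orthogonal matrix $O_i=(G^i)^{-1/2}\nabla F^i$ on $\{G^i\ge\lambda_iI\}$, put $O_i=I$ elsewhere, and let
$$\hat\beta=\int_0^\cdot O_i(X_s)\,d\beta_s\qquad\hbox{on }\{X_0\in A_i\}.$$
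We fix a Borel version of $\hat\beta$, as a functional of the path, which is valid under all $\P_x$ simultaneously.

A \emph{rotation} is a Borel map $\Theta$ of the Wiener space over $\R^n$ to itself such that, for a Brownian motion $w$, the process $\Theta(w)$ is a Brownian motion of the filtration of $w$. Then $\Theta(\hat\beta)$ is a stochastic integral against $\hat\beta$, and so is a Brownian motion of the filtration of $X$. We fix a countable set $\mathcal R$ of rotations, dense among all rotations for convergence in probability.

\subsection{The walk}
Let $0<\eta<1$ and let $J$ be an integer. Put
$$h=2^{-J}\le\eta/4,\qquad \e=\eta h,\qquad\tau=h+\e .$$
For $v\in\R^n$ let $[v]\in h\mathbf Z^n$ be obtained by rounding each coordinate down. Put $\zeta=[\hat\beta_h]$, and let $\Lambda_x$ be the law of $(X_h,\zeta)$ under $\P_x$.

\begin{lemma}
There are Borel maps $\Phi_1,\Phi_2:M\times\R^n\to M$ such that, for a Brownian motion $w$ on $\R^n$ and every $y$, the pair $(\Phi_1(y,w_h),[w_h])$ has law $\Lambda_y$ and $\Phi_2(y,w_\e)$ has law $p_\e(y,\cdot)\m$.
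\end{lemma}

\begin{proof}
The second marginal of $\Lambda_y$ is the law of $[w_h]$. Given $[w_h]$, the first coordinate of $w_h$ has a continuous distribution function, which turns it into a uniform variable independent of $[w_h]$. Use this variable to sample from $\Lambda_y(\,\cdot\,|\zeta=[w_h])$. The map $\Phi_2$ is obtained in the same way without conditioning.
\end{proof}

The \emph{walk from $y$ driven by $B$} is defined by $Y_0=y$ and, for $t\in\{0,\tau,2\tau,\dots\}$,
$$Y_{t+h}=\Phi_1(Y_t,B_{t+h}-B_t),\qquad Y_{t+\tau}=\Phi_2(Y_{t+h},B_{t+\tau}-B_{t+h}).$$
Whichever Brownian motion $B$ is used, $(Y_{k\tau})_k$ has the law of $(X_{k\tau})_k$ under $\P_y$.

\begin{theorem}\label{step}
There is a constant $c_1=c_1(K,N)$ with the following property. For each $\eta$ there are Borel sets $Z_h\subset M$ such that:
\begin{enumerate}
\item $\m(Z_h\cap E)\to0$ as $h\to0$, for every bounded Borel set $E$;
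\item for all $x,y\in M$ there are a multiple $s$ of $\tau$ with $0<s\le\eta$, and $\Theta\in\mathcal R$, for which the walk from $y$ driven by $\Theta(\hat\beta)$ satisfies
\begin{equation}\label{onestep}
\E_x\,\rho(X_s,Y_s)^2\le e^{c_1\tau}\rho(x,y)^2+c_1\tau\big(\eta+1_{Z_h}(x)+1_{Z_h}(y)\big).
\end{equation}
\end{enumerate}
\end{theorem}

The proof is given in \S\ref{sec-proof}.

\begin{theorem}\label{shadow}
There are $n$-dimensional $(\F_t)$-Brownian motions $B^{h,\eta}$ such that the walk $Y$ from $o$ driven by $B^{h,\eta}$ satisfies, for all $T,a>0$,
$$\lim_{\eta\to0}\limsup_{h\to0}\ \P_o\Big(\sup_{t\le T}\rho\big(X_t,Y_{\tau\lfloor t/\tau\rfloor}\big)>a\Big)=0 .$$
\end{theorem}

\begin{proof}
Enumerate the pairs $(s,\Theta)$, and attach to $(x,y)$ the first one which satisfies \eqref{onestep}. This choice is Borel. Let $S_0=0$, and suppose that $B$, hence $Y$, is defined up to the stopping time $S_k$. With $(s,\Theta)$ the pair attached to $(X_{S_k},Y_{S_k})$, put
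$$S_{k+1}=S_k+s,\qquad B_{S_k+t}=B_{S_k}+\Theta\big(\hat\beta(X_{S_k+\cdot})\big)_t\quad(0\le t\le s).$$
By the Markov property and L\'evy's theorem, $B$ is an $(\F_t)$-Brownian motion.

Let $d_k=\rho(X_{S_k},Y_{S_k})^2$ and $b_k=\eta+1_{Z_h}(X_{S_k})+1_{Z_h}(Y_{S_k})$. By \eqref{onestep}, the sequence $e^{-c_1\tau k}d_k-c_1\tau\sum_{j<k}b_j$ is a supermartingale started at $0$. Let $\nu=\min\{k:S_k\ge T\}$, so that $\nu\tau\le T+1$. The times $S_j$ with $j<\nu$ are distinct multiples of $\tau$ below $T$, and both $X_{k\tau}$ and $Y_{k\tau}$ have law $\delta_oP_{k\tau}$. Optional stopping therefore gives
$$a^2\,\P_o\Big(\max_{k\le\nu}d_k>a^2\Big)\le c_1e^{c_1(T+1)}\Big(\eta(T+1)+2\tau\sum_{k\tau<T}P_{k\tau}1_{Z_h}(o)\Big).$$
For any $t_0>0$ the densities $p_t(o,\cdot)$, $t_0\le t\le T$, are dominated by one integrable function. So the last term tends to $0$ with $h$, by part (1) of Theorem \ref{step}.

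Finally, every multiple of $\tau$ in $[0,T]$ is within $\eta$ of some $S_k$ with $k\le\nu$. Both $X$ and $Y$ have the law of the Brownian motion at multiples of $\tau$. Hence their largest oscillations over subintervals of $[0,T+1]$ of length $\eta$ tend to $0$ in probability as $\eta\to0$, uniformly in $h$.
\end{proof}

\section{Selection of a strong solution}\label{sec-select}

We identify frames which agree $dt\otimes\P_o$-a.e., and give them the topology of convergence in measure on bounded time intervals.

\begin{theorem}\label{main}
The filtration $(\F_t)$ is generated by an $n$-dimensional Brownian motion. The moving frames for which \eqref{sde} has a pathwise unique strong solution form a dense $G_\delta$ set.
\end{theorem}

\begin{proof}
Let $\mathcal B$ be the set of $n$-dimensional $(\F_t)$-Brownian motions. It is complete for the metric $\sum_{k\ge1}2^{-k}(1\wedge\|B_k-B'_k\|_2)$. For $\xi\in L^2(\P_o)$ and $a>0$ let
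$$\mathcal U(\xi,a)=\big\{B\in\mathcal B:\ \|\xi-\E[\xi|B]\|_2<a\big\},$$
where we condition on the whole path of $B$. This set is open, because the norm in question is the infimum of $\|\xi-g(B)\|_2$ over bounded continuous $g$.

We show that it is dense. Theorem \ref{shadow} provides $B^k\in\mathcal B$ such that $\E[\xi'|B^k]\to\xi'$ in $L^2$ for every bounded continuous cylinder function $\xi'$ of $X$, and hence for every $\xi'\in L^2$. Fix $B\in\mathcal B$ and an integer $T$. We have $d\<B,B^k\>_t=C^k_t\,dt$ with matrices $C^k_t$ of operator norm at most $1$. It follows that
$$\E[B_T|B^k]=\int_0^TA^k_t\,dB^k_t ,$$
where $A^k$ is the predictable projection of $C^k$ on the filtration of $B^k$. In particular the singular values of $A^k_t$ are at most $1$. Using the Hilbert--Schmidt norm,
$$\E\int_0^T\operatorname{dist}(A^k_t,O(n))^2dt\le\E\int_0^T\big(n-|A^k_t|^2\big)dt=nT-\|\E[B_T|B^k]\|_2^2\longrightarrow0 .$$
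Approximate $A^k$ by a predictable step process of the filtration of $B^k$ with deterministic jump times, and project its values on $O(n)$. We obtain $O(n)$-valued step processes $R^k$, extended by $I$ after $T$, such that $\tilde B^k=\int R^k\,dB^k$ satisfies $\tilde B^k_T\to B_T$ in $L^2$. By induction over the jump times, $B^k$ is a function of $\tilde B^k$. So the two generate the same $\sigma$-field, and $\tilde B^k\in\mathcal U(\xi,a)$ for large $k$. The distance from $\tilde B^k$ to $B$ is at most $2^{-T}+o(1)$, which proves density.

Since $L^2(\P_o)$ is separable, Baire's theorem shows that the $B\in\mathcal B$ which generate $\F_\infty$ form a dense $G_\delta$ set. Take such a $B$, and let $\xi$ be bounded and $\F_t$-measurable. The increments of $B$ after $t$ are independent of $\F_t$, so
$$\xi=\E[\xi|B]=\E[\xi|B_s,\,s\le t].$$
Thus $B$ generates $(\F_t)$, and $X=\mathcal I(B)$ for a non-anticipating map $\mathcal I$.

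By martingale representation, every element of $\mathcal B$, including $\beta$, is now the integral of an $O(n)$-valued process against this $B$. Hence \eqref{BU} is a homeomorphism from the frames onto $\mathcal B$. In any solution of \eqref{sde} the joint law of $(X,B)$ is the one given by \eqref{BU}. If the Brownian motion \eqref{BU} generates $(\F_t)$, every solution therefore satisfies $X=\mathcal I(B)$. This is strong existence and pathwise uniqueness. If it does not, no solution is strong.
\end{proof}

For an open set $V\ni x$, the harmonic measure of $V$ from $x$ is the law under $\P_x$ of the exit point from $V$.

\begin{corollary}\label{triple}
Let $V_1,V_2,V_3$ be disjoint bounded open subsets of $M$, and let $\omega_i$ be the harmonic measure of $V_i$ from one of its points. Then $\omega_1\wedge\omega_2\wedge\omega_3=0$.
\end{corollary}

\begin{proof}
We follow the argument of \cite{Ts,BEKSY}, and use the following theorem from there. In a Brownian filtration, let $Z^1,Z^2,Z^3$ be nonnegative continuous adapted processes started at $0$. If at most one of them is nonzero at any time and all $Z^i-Z^j$ are local martingales, then they vanish identically.

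Suppose that the minimum is not zero. By the Markov property at small times, $\omega_i$ is absolutely continuous with respect to a countable sum of exit distributions from $V_i$ with initial measures $1_L\m$, where $L\subset V_i$ is compact. So there are compact sets $L_i\subset V_i$ whose exit distributions $\hat\omega_i$ have a nonzero minimum $\mu$. Write $\mu=k_i\hat\omega_i$ with $0\le k_i\le1$. These finite measures charge no set of zero capacity.

Let $u_i\in W^{1,2}_0(V_i)$ be the quasi-continuous Green potential of $1_{L_i}$ in $V_i$. It is nonnegative, vanishes quasi-everywhere off $V_i$, and satisfies
$$\frac12\int\<\nabla u_i,\nabla v\>d\m=\int_{L_i}v\,d\m-\int v\,d\hat\omega_i$$
for bounded quasi-continuous $v\in W^{1,2}$. Let $A^i$ and $A$ be the positive continuous additive functionals of $\hat\omega_i$ and $\mu$, and let $S$ be the hitting time of $\bigcup L_i$. By \cite[Theorem 5.4.2]{FOT}, from quasi-every point, $u_i(X)-A^i$ is a continuous local martingale up to time $S$. From $\mu$-almost every point we have in addition $u_i(X_0)=0$ for all $i$, $S>0$, and $A_t>0$ for all $t>0$ \cite[\S5.1]{FOT}. Take such a point for $o$.

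Let $g^i_t$ be the last zero of $u_i(X)$ before $t$, and put $Z^i_t=k_i(X_{g^i_t})u_i(X_t)$. The measure $dA^i$ is carried by the zeros of $u_i(X)$. By the balayage formula \cite[VI.4]{RY}, up to time $S$ the process $Z^i$ is a local martingale plus $\int k_i(X)dA^i=A$. By Theorem \ref{main} and the theorem quoted above, the $Z^i$ vanish up to time $S$. Then so does $A$, a contradiction.
\end{proof}

\section{Damped parallel translation as a strong derivative}\label{sec-lin}

Let $H_t$ be the heat semigroup on 1-forms. By the domination in (A5) there are Borel matrices $k_t(x,y)$, of operator norm at most $e^{-Kt/2}$, such that
$$H_t\phi(x)=\E_x\big[k_t(x,X_t)^T\phi(X_t)\big]\quad\hbox{for a.e. }x.$$
Start $X$ from a probability measure equivalent to $\m$. For a partition $\Pi=\{0=t_0<\dots<t_r=t\}$ put
$$W^\Pi=k_{t_r-t_{r-1}}(X_{t_{r-1}},X_{t_r})\cdots k_{t_1}(X_0,X_{t_1}).$$
By the semigroup and Markov properties, $(W^\Pi)$ is a bounded martingale indexed by partitions. Its limit $W_t=W_t(X)$ is the \emph{damped parallel translation}. It satisfies
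\begin{gather*}
W^\Pi=\E[W_t|X_{t_0},\dots,X_{t_r}],\qquad \|W_t\|\le e^{-Kt/2},\\
W_{t+s}=W_s(X_{t+\cdot})W_t,\qquad H_t\phi(x)=\E_x[W_t^T\phi(X_t)].
\end{gather*}
Any integrable multiplicative functional which represents $H_t$ has the same conditional expectations $W^\Pi$, and so equals $W$. Strong continuity of $H_t$ and the norm bound give $W_t\to I$ in $L^2$ as $t\to0$. Hence $t\mapsto W_t$ is right continuous in probability.

A random curve $\gamma:[0,1]\to M$ is \emph{admissible} if its Lipschitz constant is bounded and the law of $\gamma(u)$ is at most $C\m$, with $C$ independent of $u$. By \cite[Theorem 2.3.18]{Gi} it has a velocity $\dot\gamma(u)\in\R^n$. This is a Borel function of $(\gamma,u)$ whose norm is the metric speed, and $(f\circ\gamma)'=\<\nabla f(\gamma),\dot\gamma\>$ almost everywhere for each Lipschitz $f\in W^{1,2}$.

\begin{lemma}\label{curve}
Let $\gamma$ be admissible and $s>0$. On an extension of the probability space there is an admissible curve $\sigma$ such that:
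\begin{enumerate}
\item for every $u$, the law of $\sigma(u)$ given $\gamma$ is $p_s(\gamma(u),\cdot)\m$;
\item almost surely, $\dot\sigma(u)=k_s(\gamma(u),\sigma(u))\dot\gamma(u)$ for almost every $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose compactly supported $1$-Lipschitz functions $f_i$, with span dense in $W^{1,2}$, such that $\rho(x,y)=\sup_i|f_i(x)-f_i(y)|$. Put $\iota=(f_i):M\to\R^\infty$, and let $\jmath$ be a Borel injection of $C([0,1];M)$ into $\R$. Let $\mu_u$ be the law of $(\jmath(\gamma),\iota(y))$, where $y$ has law $p_s(\gamma(u),\cdot)\m$ given $\gamma$.

Let $g$ be a smooth cylinder function, bounded with its derivatives, and put $g_a=g(a,\iota(\cdot))$. Since $\nabla P_sg_a=H_s\nabla g_a$,
$$\frac d{du}P_sg_a(\gamma(u))=\int\big\<\nabla g_a(y),k_s(\gamma(u),y)\dot\gamma(u)\big\>\,p_s(\gamma(u),y)\,\m(dy).$$
In integrated form this holds almost surely for all rational $a$, and so for all $a$. Take $a=\jmath(\gamma)$. We find that $(\mu_u)$ solves the continuity equation in $\R\times\R^\infty$ for the Borel vector field with the bounded components $0$ and $\<\nabla f_i(y),k_s(\gamma(u),y)\dot\gamma(u)\>$, $i\ge1$.

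By the superposition principle of L.~Ambrosio and D.~Trevisan \cite[Theorem 7.1]{AT}, there is a random integral curve of this field whose marginals are the $\mu_u$. Its first coordinate is constant and determines $\gamma$. For rational $u$ the remaining coordinates are almost surely of the form $\iota(\sigma(u))$, and
$$\rho(\sigma(u),\sigma(u'))\le e^{-Ks/2}\int_u^{u'}|\dot\gamma| .$$
So $\sigma$ extends to a Lipschitz curve satisfying (1). It is admissible because $\m$ is invariant. Part (2) follows since the $\nabla f_i$ span $\R^n$ almost everywhere.
\end{proof}

\begin{theorem}\label{deriv}
Let $\gamma$ be admissible. On a suitable filtered probability space there is a continuous process $(X_t(u))_{t\ge0,\,0\le u\le1}$, with $X_0=\gamma$, such that:
\begin{enumerate}
\item each $X(u)$ is a Brownian motion relative to the given filtration;
\item almost surely, $\rho(X_t(u),X_t(u'))\le e^{-Kt/2}\int_u^{u'}|\dot\gamma|$ for all $t$ and $u<u'$;
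\item for every $t$, almost surely, $\partial_uX_t(u)=W_t(X(u))\,\dot\gamma(u)$ for almost every $u$.
\end{enumerate}
\end{theorem}

\begin{proof}
Iterate Lemma \ref{curve} with $s=2^{-l}$ to get a Markov chain of curves $X^l_t$, and extend it as a step function of $t$. At the grid times it satisfies (1) and (2). It also satisfies (3) with $W^{\Pi_l}$ in place of $W_t$, where $\Pi_l$ is the partition of $[0,t]$ of mesh $2^{-l}$.

By the Arzel\`a--Ascoli theorem, a subsequence of $(X^l_t)_{t\text{ dyadic}}$ converges in law. Since $P_s$ preserves bounded continuous functions, (1) and (2) hold for the limit at dyadic times. By (1) for rational $u$ together with (2), the limit has a jointly continuous extension. Then (1) and (2) hold at all times, in the natural filtration of the family.

It remains to prove that, for compactly supported Lipschitz $f$ and $a<b$,
\begin{equation}\label{intid}
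f(X_t(b))-f(X_t(a))=\int_a^b\big\<\nabla f(X_t(u)),W_t(X(u))\dot\gamma(u)\big\>\,du .
\end{equation}
Let $t$ be dyadic, let $\delta>0$, and give $u$ the uniform law. By martingale convergence there is $l_0$ such that $\E|W^{\Pi_l}-W_t|<\delta$ for $l\ge l_0$. The law of $(u,\gamma,(X^l_r(u))_{r\in\Pi_{l_0}})$ is the same for all $l\ge l_0$ and for the limit. So there is one bounded continuous function $g$ of these variables which is within $C\delta$ in $L^1$ of the integrand, both for every $l\ge l_0$ and for the limit. Consequently
$$\E\Big|f(X^l_t(b))-f(X^l_t(a))-\int_a^bg\,du\Big|\le C\delta .$$
This inequality passes to the limit, and letting $\delta\to0$ gives \eqref{intid}. Both $W_t(X(u))$ and $\nabla f(X_t(u))$ are bounded and right continuous in probability, so \eqref{intid} extends to all $t$.
\end{proof}

\section{Proof of Theorem \ref{step}}\label{sec-proof}

We fix $\eta$. In this section $C$ depends only on $K$, $N$ and $\eta$; any further dependence is shown by subscripts. The functions $V(z,t)$ and $q^a_t$ are defined in Appendix~\ref{app-rcd}. The seminorm
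$$\N_x(u)=\big\|u(X_h)-\E_x[u(X_h)|\zeta]\big\|_{L^2(\P_x)}$$
measures how far $u(X_h)$ is from being determined by the noise. We apply it to heat kernels at all scales between $\e$ and $1$. Put
$$s_{-1}=\e,\quad t_{-1}=h,\qquad s_j=t_j=2^jh\quad(0\le j\le J),\qquad u_{j,z}=p_{s_j}(\cdot,z).$$

\subsection{Preliminary computations}

\begin{lemma}\label{crude}
For $-1\le j\le J$ and $x,z\in M$,
$$\operatorname{Lip}(u_{j,z})\le\frac C{\sqrt{t_j}\,V(z,t_j)},\qquad
\operatorname{Var}_x\big(u_{j,z}(X_h)\big)^{1/2}\le C\sqrt{h/t_j}\;q^{12}_{t_j}(x,z).$$
\end{lemma}

\begin{proof}
The first bound follows from (A1) and doubling. Let $j\ge0$, $t=t_j$ and $r=\rho(x,x')$. A point $y$ on a geodesic from $x$ to $x'$ satisfies $\rho(y,z)^2\ge\frac14\rho(x,z)^2-\frac13r^2$. Hence
$$|p_t(x',z)-p_t(x,z)|\le C\frac r{\sqrt t}\,e^{r^2/(9h)}q^{12}_t(x,z).$$
Take $x'=X_h$ and use $\E_xe^{\rho(x,X_h)^2/(4h)}\le C$. For $j=-1$ we have
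$$\E_x\,p_\e(X_h,z)^2\le CV(z,\e)^{-1}p_{h+\e}(x,z)\le Cq^{12}_h(x,z)^2 .\qedhere$$
\end{proof}

\begin{lemma}\label{chart}
Let $A$ be one of the sets $A_i$.
\begin{enumerate}
\item For $u\in W^{1,2}$, $\int_A\N_x(u)^2\,\m(dx)=o(h)$.
\item For a bounded Borel set $E$ and $0<t\le1$,
$$\int_A\int_EV(z,t)\,\N_x(p_t(\cdot,z))^2\,\m(dz)\,\m(dx)\le C_{A,E}\,h^2/t^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $i$ from $F^i,G^i,O_i,\lambda_i$, and write $\E_\m=\int\E_x\,\m(dx)$. By the spectral theorem,
\begin{equation}\label{spec}
\E_\m|w(X_s)-w(X_0)|^2\le s\|\nabla w\|_2^2,\qquad w\in W^{1,2}.
\end{equation}
For $u\in\T$ let $v=(G\vee\lambda)^{-1/2}\nabla F\,\nabla u$, where $G\vee\lambda$ is defined by functional calculus. The matrix $(G\vee\lambda)^{-1/2}$ is a bounded Lipschitz function of $G$. The entries of $G$ and of $\nabla F\,\nabla u$ are inner products of gradients of test functions. So by (A3), $v\in W^{1,2}(M;\R^n)$ and
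$$|v|\le|\nabla u|,\qquad|\nabla v|\le C_A\big(|\Hess u|+|\nabla u||\Hess F|\big).$$
Moreover $v=O\nabla u$ on $\{G\ge\lambda I\}$, while $G\ge2\lambda I$ on $A$. Therefore, for almost all $x\in A$ and $x'\in M$,
$$|O\nabla u(x')-v(x)|\le|v(x')-v(x)|+2\lambda^{-1}|\nabla u(x')|\,|G(x')-G(x)| .$$
Now $\N_x(u)$ is at most the $L^2(\P_x)$ norm of
\begin{align*}
u(X_h)-u(x)-\<v(x),\zeta\>={}&\int_0^h\<O\nabla u(X_s)-v(x),d\hat\beta_s\>\\
&+\frac12\int_0^h\Delta u(X_s)\,ds+\<v(x),\hat\beta_h-\zeta\>,
\end{align*}
and $|\hat\beta_h-\zeta|\le\sqrt n\,h$. Using \eqref{spec} for $v$ and the Hessian bound in (A3), we get
\begin{equation}\label{Nu}
\begin{split}
\int_A\N_x(u)^2\,\m(dx)\le{}&C_Ah^2\int\big((\Delta u)^2+|\nabla u|^2(1+|\Hess F|^2)\big)d\m\\
&+C_A\int_0^h\E_\m\big[|\nabla u(X_s)|^2|G(X_s)-G(X_0)|^2\big]ds .
\end{split}
\end{equation}

For fixed $u\in\T$ the right side is $O(h^2)$, by \eqref{spec} for $G$. For any $u\in W^{1,2}$, \eqref{spec} gives $\int\N_x(u)^2\m(dx)\le h\|\nabla u\|_2^2$. Part (1) follows because $\T$ is dense.

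For (2) take $u_z=V(z,t)^{1/2}p_t(\cdot,z)$. We have $\|p_{t/2}(\cdot,z)\|_2^2=p_t(z,z)\le C/V(z,t)$, so the spectral theorem gives $\|\Delta u_z\|_2^2+\|\nabla u_z\|_2^2\le C/t^2$. By (A1), $\int|\nabla u_z(x')|^2\m(dz)\le C/t$ for almost every $x'$. Now integrate \eqref{Nu} over $z\in E$, and use \eqref{spec} for $G$ again.
\end{proof}

\subsection{Summation over the scales}
For $-1\le j\le J$ let $\delta_j(x)$ be the smallest number such that
\begin{equation}\label{deltaj}
\N_x(u_{j,z})\le\delta_j(x)\sqrt{h/t_j}\;p_{24t_j}(x,z)\qquad\hbox{for all }z\in M .
\end{equation}
Both sides are continuous in $z$, so $\delta_j$ is Borel. Put $\delta^h=\sum_{j=-1}^J\delta_j$.

\begin{proposition}\label{small}
As $h\to0$, $\delta^h\to0$ in $L^1(A_i,\m)$ for every $i$.
\end{proposition}

\begin{proof}
Let $A=A_i$ and
$$a_j(x)=\sqrt{t_j/h}\;\sup_zV(z,t_j)\,\N_x(u_{j,z}).$$
Lemma \ref{crude} also bounds $\N_x(u_{j,z})$. The geometric mean of the two bounds is $C\sqrt{a_j(x)}\sqrt{h/t_j}\,q^{24}_{t_j}(x,z)$. Hence $\delta_j\le C\sqrt{a_j}$ by (A1).

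\emph{Small scales.} Let $X^*_h$ be a conditionally independent copy of $X_h$ given $\zeta$, and put $r_h(x)^2=h^{-1}\E_x\rho(X_h,X^*_h)^2$. Then $r_h\le C$. Since
$$2\N_x(u)^2=\E_x|u(X_h)-u(X_h^*)|^2,$$
Lemma \ref{crude} gives $a_j\le Cr_h$. By (A4), $A$ is covered up to a null set by countably many Borel sets $L\subset A$, on each of which some compactly supported Lipschitz map $\varphi:M\to\R^k$ is bi-Lipschitz. Distinguish whether $X_h$ and $X_h^*$ both lie in $L$, and use $\E_x\rho(x,X_h)^4\le Ch^2$. We obtain
$$r_h(x)^2\le C_Lh^{-1}\sum_{l\le k}\N_x(\varphi_l)^2+C\,\P_x(X_h\notin L)^{1/2}.$$
The integral over $L$ tends to $0$, by Lemma \ref{chart}(1) and the strong continuity of $P_t$. As $r_h$ is bounded, $\int_A\delta_j\,d\m\to0$ for each fixed $j$.

\emph{Large scales.} Let $j\ge1$ and $t=t_{j-1}\ge h$. Let $E$ be the $R$-neighbourhood of $A$, and let $I_j(x)^2$ be the inner integral in Lemma \ref{chart}(2). By the semigroup property,
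$$\N_x(u_{j,w})\le\int\N_x(p_t(\cdot,z))\,p_t(z,w)\,\m(dz).$$
By the Cauchy--Schwarz inequality and (A1), the integral over $E$ is at most $CI_j(x)/V(w,t)$. For $x\in A$ and $z\notin E$, Lemma \ref{crude} gives
$$\N_x(p_t(\cdot,z))\le C\sqrt{h/t}\;tR^{-2}q^{24}_t(x,z),$$
and $p_t(z,w)\le C/V(w,t)$. Altogether
$$a_j\le C2^{j/2}I_j+Ct_jR^{-2}\quad\hbox{on }A,\qquad\|I_j\|_{L^2(A)}\le C_{A,R}\,2^{-j}.$$
Since $\sum_j\sqrt{t_j}\le C$, it follows that, uniformly in $h$,
$$\int_A\sum_{j_0<j\le J}\delta_j\,d\m\le C_{A,R}\,2^{-j_0/4}+C\,\m(A)/R .$$
Let $h\to0$, then $j_0\to\infty$, and then $R\to\infty$.
\end{proof}

\subsection{Transfer of a coupling}
On $M\times M$ put
$$\Psi=1+\rho^2,\qquad Q_t=e^{-ct}P_t\otimes P_t,\qquad D_t=\Psi-Q_t\Psi ,$$
with $c$ as in (A2). Then $Q_t\Psi$ is continuous and $Q_t\Psi\le\Psi$. Hence $0\le D_t\le\Psi$, and $D_t$ is nondecreasing in $t$.

\begin{lemma}\label{transfer}
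Let $x,y\in M$ satisfy
\begin{equation}\label{deficit}
D_t(x,y)\le(3c+2/\eta)\,t\,\Psi(x,y)\qquad\hbox{for all }t\ge h .
\end{equation}
Consider two random vectors of the form $(\xi,\zeta,\xi',\zeta')$, in each of which $(\xi,\zeta)$ has law $\Lambda_x$ and $(\xi',\zeta')$ has law $\Lambda_y$. If $(\zeta,\zeta')$ has the same law in both, then the two values of $\E\,Q_\e\Psi(\xi,\xi')$ differ by at most
$$C_0\,\big(\delta^h(x)+\delta^h(y)\big)\,h\,\Psi(x,y),\qquad C_0=C_0(K,N,\eta).$$
\end{lemma}

\begin{proof}
Put $g_{-1}=D_{h-\e}$, $g_j=D_{t_j}$ for $0\le j<J$, and $g_J=\Psi$. These functions are nonnegative, and by telescoping
$$Q_\e\Psi=\sum_{j=-1}^JQ_{s_j}g_j .$$
For $j<J$ we have $Q_{24t_j}g_j\le Q_{24t_j}D_{t_j}\le D_{25t_j}$. Also $Q_{24t_J}g_J\le\Psi$ and $t_J=1$. So \eqref{deficit} gives, for all $j$,
\begin{equation}\label{gj}
(P_{24t_j}\otimes P_{24t_j})g_j(x,y)\le Ct_j\Psi(x,y).
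\end{equation}

Fix $j$ and $z,w\in M$. Let $a=u_{j,z}(\xi)$ and $b=u_{j,w}(\xi')$, and put $\tilde a=\E[a|\zeta]$ and $\tilde b=\E[b|\zeta']$. As functions of $\zeta$ and $\zeta'$, these conditional expectations are determined by $\Lambda_x$ and $\Lambda_y$. Hence $\E[\tilde a\tilde b]$ is the same for both random vectors. Moreover
$$\E[ab]-\E[\tilde a\tilde b]=\operatorname{Cov}(a-\tilde a,b)+\operatorname{Cov}(\tilde a,b-\tilde b).$$
By \eqref{deltaj} and Lemma \ref{crude}, the two values of $\E[ab]$ therefore differ by at most
$$C\big(\delta_j(x)+\delta_j(y)\big)\frac h{t_j}\,p_{24t_j}(x,z)\,p_{24t_j}(y,w).$$
Integrate against $e^{-cs_j}g_j(z,w)\,\m(dz)\m(dw)$, use \eqref{gj}, and sum over $j$.
\end{proof}

The coupling to be transferred is a weak form of the one in \cite{St}. We include the argument because we need a common filtration.

\begin{lemma}\label{exact}
For all $x,y$ there are Brownian motions $X$ and $X'$ from $x$ and $y$, relative to one filtration, such that $\E\rho(X_h,X'_h)^2\le e^{ch}\rho(x,y)^2$.
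\end{lemma}

\begin{proof}
Choose a Borel kernel of optimal couplings of the heat kernels at time $2^{-l}$, and run the resulting Markov chain on $M\times M$. By (A2) it satisfies the bound when $l\ge J$. Take a limit point in law, at dyadic times, as $l\to\infty$. The bound is preserved. So is the identity $\E[f(X_{t+s})\Gamma]=\E[P_sf(X_t)\Gamma]$, for bounded continuous $f$ and bounded continuous functions $\Gamma$ of the past of the pair; the same holds for $X'$. Both components then extend continuously to all times, and the identities extend with them.
\end{proof}

\subsection{End of the proof}
Let $Z_h=\{2C_0\delta^h>\eta\}$. Proposition \ref{small} gives part (1) of Theorem~\ref{step}. For part (2) it suffices to find an arbitrary rotation which satisfies \eqref{onestep} strictly, because by Lemma \ref{lusin} it can then be replaced by one from $\mathcal R$.

Let $s$ be a multiple of $\tau$. By Lemmas \ref{lusin} and \ref{chatter}, rapid changes of sign give rotations for which $\E_x\Psi(X_s,Y_s)$ is arbitrarily close to $(P_s\otimes P_s)\Psi(x,y)$. We call this independent motion.

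\emph{Case 1: $x$ or $y$ lies in $Z_h$.} Use independent motion with $s=\tau$. Since $(P_\tau\otimes P_\tau)\Psi\le e^{c\tau}\Psi$, we get \eqref{onestep} for $c_1$ large enough in terms of $c$.

\emph{Case 2: $(P_s\otimes P_s)\Psi(x,y)\le\Psi(x,y)$ for some multiple $s$ of $\tau$ in $(0,\eta]$.} Use independent motion up to this time $s$.

\emph{Case 3: neither of the above.} Then $D_s(x,y)\le cs\Psi(x,y)$ for every multiple $s$ of $\tau$ in $(0,\eta]$. If $h\le t\le\eta/2$, there is such a multiple in $[t,3t]$. If $t>\eta/2$, then $D_t\le\Psi\le2t\Psi/\eta$. So \eqref{deficit} holds.

Take $X,X'$ from Lemma \ref{exact}. Then $\hat\beta(X)$ and $\hat\beta(X')$ are Euclidean Brownian motions of one filtration, and
$$\E\,Q_\e\Psi(X_h,X'_h)\le1+e^{ch}\rho(x,y)^2 .$$
By Lemma \ref{emery} there are rotations $\Theta_k$ such that $(\hat\beta,\Theta_k(\hat\beta))$ converges in law, on $[0,h]$, to $(\hat\beta(X),\hat\beta(X'))$. Under $\P_x$, let $Y^k$ be the walk from $y$ driven by $\Theta_k(\hat\beta)$. The vectors
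$$\big(X_h,\ \zeta,\ Y^k_h,\ [\Theta_k(\hat\beta)_h]\big)$$
are couplings of $\Lambda_x$ and $\Lambda_y$, so a subsequence converges in law. The rounding map is almost surely continuous. Hence the second and fourth coordinates of the limit have the joint law of $([\hat\beta(X)_h],[\hat\beta(X')_h])$. Lemma \ref{transfer} applies to this limit and to the exact coupling. Since $x,y\notin Z_h$, uniform integrability gives, for a suitable $k$,
$$\E_x\,Q_\e\Psi(X_h,Y^k_h)<1+e^{ch}\rho(x,y)^2+2\eta h\,\Psi(x,y).$$

Use $\Theta_k$ on $[0,h]$ and rapid changes of sign after time $h$. By Lemmas \ref{lusin} and \ref{chatter} and the Markov property, $\E_x\Psi(X_\tau,Y_\tau)$ can be made arbitrarily close to
$$\E_x(P_\e\otimes P_\e)\Psi(X_h,Y^k_h)=e^{c\e}\,\E_xQ_\e\Psi(X_h,Y^k_h).$$
We have found a rotation for which
$$\E_x\rho(X_\tau,Y_\tau)^2<e^{c\eta h}(e^{ch}+2\eta h)\,\rho(x,y)^2+\big(e^{c\eta h}(1+2\eta h)-1\big).$$
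The right side is at most $e^{c_1\tau}\rho(x,y)^2+c_1\eta\tau$, with $c_1$ depending only on $c$. This completes the proof of Theorem \ref{step}.\qed

\appendix

\section{Facts on $\RCD(K,N)$ spaces}\label{app-rcd}

The space $M$ is proper, geodesic and uniformly locally doubling, and $P_t$ is conservative. Let $V(z,t)$ be the measure of the ball of radius $\sqrt t$ about $z$, and put
$$q^a_t(x,z)=V(z,t)^{-1}\exp\big(-\rho(x,z)^2/(at)\big).$$
The test functions $\T$ are the bounded Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}\cap L^\infty$.

\medskip
(A1) \emph{Heat kernel bounds} \cite[R.~Jiang, H.~Li and H.~Zhang]{JLZ}. The kernel is continuous. For $0<t\le2$ and $a\ge1$,
$$p_t(\cdot,z)+\sqrt t\,|\nabla p_t(\cdot,z)|+t\,|\Delta p_t(\cdot,z)|\le Cq^3_t(\cdot,z),\qquad q^a_t\le C_a\,p_{at},$$
where the constants depend also on $K$ and $N$. Similar bounds hold on any bounded time interval. In particular $p_t(\cdot,z)\in\T$, $\int q^a_t(x,z)\m(dz)\le C_a$, and $\E_xe^{\rho(x,X_t)^2/(4t)}\le C$.

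\medskip
(A2) \emph{Contraction and Laplacian comparison} \cite{AGS,EKS}. The quadratic Wasserstein distance between $p_t(x,\cdot)\m$ and $p_t(y,\cdot)\m$ is at most $e^{-Kt/2}\rho(x,y)$. There is $c=c(K,N)\ge|K|$ such that
$$P_t\big(1+\rho(\cdot,y)^2\big)(x)\le e^{ct/2}\big(1+\rho(x,y)^2\big)\qquad\hbox{for all }t,x,y .$$
The latter follows from the Wasserstein estimate of \cite{EKS} for two different times, one of them zero.

\medskip
(A3) \emph{Second order calculus} \cite[N.~Gigli]{Gi}. The space $\T$ is dense in $W^{1,2}$, and its gradients generate the tangent module. For $u,f\in\T$ we have $\<\nabla u,\nabla f\>\in W^{1,2}$ and
$$|\nabla\<\nabla u,\nabla f\>|\le|\Hess u||\nabla f|+|\Hess f||\nabla u|,\qquad\|\Hess u\|_2^2\le\|\Delta u\|_2^2-K\|\nabla u\|_2^2 .$$

\medskip
(A4) \emph{Structure.} Up to a null set, $M$ is a countable union of Borel sets, each bi-Lipschitz equivalent to a subset of a Euclidean space \cite[A.~Mondino and A.~Naber]{MN}. The tangent module has constant dimension, by \cite[E.~Bru\`e and D.~Semola]{BS} together with \cite{GP}.

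\medskip
(A5) \emph{Heat flow on 1-forms} \cite{Gi,Br}. The semigroup $H_t$ of one half of the Hodge Laplacian is strongly continuous on $L^2$. It satisfies $\nabla P_tf=H_t\nabla f$ for $f\in W^{1,2}$, and $|H_t\phi|\le e^{-Kt/2}P_t|\phi|$. This is used only in \S\ref{sec-lin}.

\section{Convergence of couplings}\label{app-coup}

All random variables below take values in Polish spaces.

\begin{lemma}\label{lusin}
Suppose that $(\xi_k,\xi'_k)\to(\xi,\xi')$ in law, and that the laws of $\xi_k$ and of $\xi_k'$ do not depend on $k$. Then $(\Phi(\xi_k),\Phi'(\xi'_k))\to(\Phi(\xi),\Phi'(\xi'))$ in law for all Borel maps $\Phi,\Phi'$. If these variables lie in $M$ and have finite second moments, the expected squared distances converge.
\end{lemma}

\begin{proof}
The pairs are tight, so it suffices to test against products $g(\Phi)g'(\Phi')$ with $g,g'$ bounded. Approximate each factor, in $L^1$ of the fixed marginal, by a bounded continuous function. The last assertion follows by uniform integrability.
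\end{proof}

\begin{lemma}\label{chatter}
Let $w$ be a Brownian motion on $\R^n$ relative to some filtration, and let $\Xi$ be any random variable on the same space. Fix $t_0\ge0$, and put $w^k=\int_{t_0}^{t_0+\cdot}(-1)^{\lfloor ks\rfloor}dw_s$. Then $(\Xi,w^k)$ converges in law to $(\Xi,w')$, where $w'$ is a Brownian motion independent of $\Xi$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a deterministic step function with compact support in $[t_0,\infty)$, and let $\mathcal E^k$ be the stochastic exponential of $i\int(-1)^{\lfloor ks\rfloor}\<\varphi_s,dw_s\>$. Let $\xi$ be a bounded function of $\Xi$. Write $\int\psi_s\,ds$ for the bracket of its martingale with $w$, so that $\psi\in L^2(ds\otimes\P)$. Then
$$\E[\xi\mathcal E^k_\infty]-\E\xi=i\int(-1)^{\lfloor ks\rfloor}\,\E\big[\mathcal E^k_s\<\varphi_s,\psi_s\>\big]ds .$$
The maps $s\mapsto\mathcal E^k_s\in L^2(\P)$ are uniformly bounded and equicontinuous. Approximating $\psi$ by step functions of time shows that the right side tends to $0$. With tightness, this proves the lemma.
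\end{proof}

The last lemma is \cite[Proposition 2]{Em}; see also \cite[\S4.2]{CL}.

\begin{lemma}[M.~\'Emery]\label{emery}
Let $w,w'$ be $n$-dimensional Brownian motions relative to one filtration. There are rotations $\Theta_k$ such that $(w,\Theta_k(w))\to(w,w')$ in law on $[0,1]$.
\end{lemma}

\end{document}
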